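\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\tw}[1]{\langle T_{#1}\rangle}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\PMap}{PMap}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\QC}{QC}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Fill}{fill}

\title{Quasi-isometric rigidity of surface Houghton groups}
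\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the quasi-isometries of a surface Houghton group are induced by quasiconformal homeomorphisms of the underlying surface. We deduce that every finitely generated group quasi-isometric to a surface Houghton group virtually maps to one, with locally finite kernel and locally finite index.
\end{abstract}

\maketitle

\section{Introduction}

Surface Houghton groups are finitely generated groups of mapping classes of the orientable surface $\Sigma_r$ with $r\ge2$ ends, each accumulated by genus. They were defined by Aramayona, Bux, Kim and Leininger \cite{ABKL}.

These groups lie between two well-studied families. On one side, they contain the mapping class groups of the compact subsurfaces of $\Sigma_r$, and every end periodic homeomorphism is conjugate into one of them \cite{FKLL}. On the other side, they are modeled on Houghton's groups, and like those they are of type $F_{r-1}$ but not $FP_r$ \cite{ABKL,Brown}. Aramayona, Domat and Leininger \cite{ADL} classified them up to isomorphism and commensurability, and deduced from the finiteness properties that two of them are quasi-isometric exactly when they have the same $r$. This leaves the two rigidity questions: what are the quasi-isometries, and which other groups have the same geometry?

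For mapping class groups of finite-type surfaces these questions were answered by Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} and Hamenst\"adt \cite{Ham}. Their arguments rest on finite rank, whereas a surface Houghton group contains free abelian groups of infinite rank. For Houghton's groups, the commensurator is known to embed in the quasi-isometry group \cite{BCMR}. We are not aware of an answer to either question for any group of Houghton type. In this paper we treat both for surface Houghton groups.

Full definitions are in Section~\ref{sec:prelim}. In brief, $\Sigma_r$ is cut into a compact core of genus $g$ and $r$ infinite chains of identical pieces of genus $h$. The group $B(g,h,r)$ consists of the mapping classes that carry almost every piece to a piece by the preferred identification, and $PB(g,h,r)$ is the subgroup fixing the ends. Give $\Sigma_r$ a complete hyperbolic metric that is periodic in each end, and a base point. An element of the extended mapping class group $\Map^\pm(\Sigma_r)$ is \emph{$L$--bounded} if it has an $L$--bi-Lipschitz representative moving the base point at most $L$. The classes that are $L$--bounded for some $L$ form the \emph{quasiconformal mapping class group} $\QC(\Sigma_r)$; these are the classes with a quasiconformal representative, of either orientation \cite{DE}. Finally, a subgroup of $PB(0,1,r)$ has \emph{locally finite index} if it contains a finite index subgroup of $\Map(W)$ for every compact subsurface $W$, and has finite index image in $PB(0,1,r)/\Map_c(\Sigma_r)\cong\ZZ^{r-1}$.

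\begin{theorem}\label{thm:main}
Let $g\ge0$, $h\ge1$, $r\ge2$, and $B=B(g,h,r)$.
\begin{enumerate}
\item For every quasi-isometry $F\colon B\to B$ there is a unique $f\in\Map^\pm(\Sigma_r)$ such that, for some $L$,
\[F(x)^{-1}fx\ \text{ is $L$--bounded for all }x\in B.\]
One can take $L$ to depend only on the quasi-isometry constants of $F$.
\item The assignment $F\mapsto f$ is a homomorphism from the quasi-isometry group $\QI(B)$ onto $\QC(\Sigma_r)$.
\item If a finitely generated group is quasi-isometric to $B$, then it has a finite index subgroup that maps to $PB(0,1,r)$ with locally finite kernel and with image of locally finite index.
\end{enumerate}
\end{theorem}

The $L$--bounded classes form a compact subset of $\Map^\pm(\Sigma_r)$. Part (1) thus says that every quasi-isometry is a left multiplication up to a compact error, where in finite type the error is finite.

\begin{remark}
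The proof exploits the failure of $FP_r$, and does not use the finite-type rigidity theorem. The mechanism is easiest to see for $r=2$. Let $S$ be a compact subsurface with one boundary component, and choose a handle shift $t$ and a twist $s$ in one of its handles, both supported away from $S$. The loop $[s,t^Nst^{-N}]$ in the Cayley graph cannot be filled by short relators. In the square complex of \cite{ABKL}, this means that it encircles a square of great height. The loop commutes with $\Map(S)$, so its $\Map(S)$--translates differ from one another by short relators. Both properties survive a quasi-isometry. Hence the images of all the translates encircle one and the same square, and the image of $\Map(S)$ is trapped near the stabilizer of that square. This stabilizer is the mapping class group of a compact subsurface. Intersecting several such constraints shows that Dehn twists go to Dehn twists.

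The closest precedent for this idea is the use of coarse non-simple-connectivity by Genevois and Tessera \cite{GT1,GT2}, in their work on lamplighters and halo products. For lamplighters over $\ZZ$, rigidity was proved by Eskin, Fisher and Whyte \cite{EFW} using coarse differentiation.
\end{remark}

The proof of part (3) gives the following for torsion-free groups.

\begin{corollary}\label{cor:tf}
A torsion-free finitely generated group quasi-isometric to $B(g,h,r)$ embeds in $\QC(\Sigma_r)$, and virtually embeds in $B(0,1,r)$.
\end{corollary}

Neither occurrence of ``locally'' can be removed from part (3).

\begin{theorem}\label{thm:sharp}
The following groups are quasi-isometric to $B(g,h,r)$:
\begin{enumerate}
\item for each prime $p$, a group $A_p\rtimes PB(0,1,r)$, where $A_p$ is an infinite elementary abelian $p$--group;
\item a torsion-free subgroup of infinite index in $PB(0,1,r)$ that is not abstractly commensurable with $B(g,h,r)$.
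\end{enumerate}
\end{theorem}

It is asked in \cite[Question 1]{ADL} how the asymptotically rigid mapping class groups of Cantor surfaces are classified up to quasi-isometry. We do not settle this. Those groups are of type $F_\infty$ \cite{ABFPW}, so the cycles used here do not exist, but Theorem~\ref{thm:main} suggests the following.

\begin{question}
Is every quasi-isometry between asymptotically rigid mapping class groups of Cantor surfaces induced by a homeomorphism?
\end{question}

\section{Preliminaries}\label{sec:prelim}

Fix $r\ge2$, and write $\Sigma=\Sigma_r$ and $[r]=\{1,\dots,r\}$. A \emph{curve} is an isotopy class of essential simple closed curves, and it \emph{lies in} a subsurface if some representative does. For a compact subsurface $W$, we write $\Map(W)$ for the group of mapping classes supported in $W$. The union of these groups is $\Map_c(\Sigma)$. We use standard facts from \cite{FM}, and the Alexander method for infinite-type surfaces \cite{HMV}.

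Let $Y^h$ be the surface of genus $h$ with two boundary components. A \emph{$(g,h)$--rigid structure} \cite[Section 2]{ADL} divides $\Sigma$ into a \emph{core} of genus $g$ and $r$ infinite chains of \emph{pieces}. Each piece is the image of a preferred embedding $\iota_j\colon Y^h\to\Sigma$, and consecutive pieces are always glued by the same map. The group $B(g,h,r)$ consists of the classes of orientation preserving homeomorphisms that have the form $\iota_k\iota_j^{-1}$ on all but finitely many pieces. Every $(g,h)$--structure is obtained from a $(0,1)$--structure by adding $g$ pieces to the core and grouping the others in blocks of $h$. It is then said to be \emph{engulfed} by the $(0,1)$--structure, and $B(g,h,r)$ has finite index in $B(0,1,r)$ \cite[Lemma 3.1]{ADL}.

Fix a $(0,1)$--structure, and put $G=PB(0,1,r)$. Let $Y_{i,k}$ be the $k$th piece towards the $i$th end, and set
\[U_{i,n}=\bigcup_{k>n}Y_{i,k},\qquad \alpha_{i,n}=\partial U_{i,n},\qquad W_n=\overline{\Sigma-\textstyle\bigcup_iU_{i,n}}.\]
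Let $\tau_i\colon U_{i,0}\to U_{i,1}$ be the shift given by the preferred embeddings. A mapping class is \emph{rigid} on $U_{i,n}$ if it has a representative agreeing there with a power of $\tau_i$.

If a curve $\beta$ cuts off the $i$th end, its \emph{position} is $N$ minus the genus between $\beta$ and $\alpha_{i,N}$, for $N$ large. A pure mapping class $f$ adds a constant $\Phi_i(f)$ to these positions. This defines the \emph{flux} homomorphism $\Phi=(\Phi_1,\dots,\Phi_r)$ of \cite{APV}, from $\PMap(\Sigma)$ to the vectors of sum zero in $\ZZ^r$. Its restriction to $G$ is surjective with kernel $\Map_c(\Sigma)$. In particular $G$ is torsion-free. Every finite index subgroup of $G$ contains $\Map_c(\Sigma)$ \cite[Proposition 2.1]{ADL}.

Any two periodic metrics are bi-Lipschitz equivalent. We choose one in which $\alpha_{i,n}$ is geodesic for $n\ge1$ and $\tau_i$ is isometric on $U_{i,1}$. Elements of $B(0,1,r)$ are bounded, and products and inverses of $L$--bounded classes are $L'$--bounded with $L'=L'(L)$. Since $G$ and $B(g,h,r)$ have finite index in $B(0,1,r)$, \emph{it suffices to prove our theorems for $G$}.

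Choose a pants decomposition containing the curves $\alpha_{i,n}$, and a dual curve for each pants curve, all periodic in each $U_{i,1}$. We call these curves \emph{standard}.

\begin{lemma}\label{lem:bounded}
\begin{enumerate}
\item The $L$--bounded classes send any given curve to only finitely many curves. Hence $\Phi$ is bounded on the pure $L$--bounded classes, and only finitely many $L$--bounded elements of $G$ are rigid outside a given $W_n$.
\item For each $\ell$ there is $D$ such that a curve of length at most $\ell$ which cuts off the $i$th end, and has position $k\ge D$, lies strictly between $\alpha_{i,k-D}$ and $\alpha_{i,k+D}$.
\item For each $\ell$ there is $L$ such that a class sending every standard curve to a curve of length at most $\ell$ has an $L$--bi-Lipschitz representative.
\end{enumerate}
\end{lemma}

\begin{proof}
Loops of bounded length meeting a compact set represent finitely many curves. Together with the Alexander method, this gives (1). The geodesic in (2) must meet $Y_{i,k}\cup Y_{i,k+1}$ because of its position, and its diameter is at most $\ell$. For (3), pull back the metric. The lengths of the pants curves lie between the systole of $\Sigma$ and $\ell$, and the dual curves bound the twist parameters. The required map can therefore be built on each pair of pants from a compact family of models.
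\end{proof}

We will recover homeomorphisms from the following theorem of Hern\'andez Hern\'andez and Valdez. It holds whenever all ends are accumulated by genus.

\begin{theorem}[{\cite[Theorem 1]{HV}}]\label{thm:HV}
Every permutation of the nonseparating curves of $\Sigma$ that preserves disjointness in both directions is induced by a unique element of $\Map^\pm(\Sigma)$.
\end{theorem}

Give $G$ a left-invariant word metric $d$. A map $F\colon G\to G$ is a \emph{$K$--quasi-isometry} if there is a map $\bar F$ such that both satisfy $d(Fx,Fy)\le Kd(x,y)+K$, and both compositions move points at most $K$. For $A,A'\subset G$, write $A\preceq A'$ if $A$ lies in a bounded neighborhood of $A'$, and $A\approx A'$ if also $A'\preceq A$. For a point $\sigma$ of a $G$--set, $A\preceq\Stab(\sigma)$ if and only if $A^{-1}\sigma$ is finite. It follows that for subgroups $H,H'$,
\begin{equation}\label{eq:int}
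A\preceq H\ \text{ and }\ A\preceq H'\quad\Longrightarrow\quad A\preceq H\cap H'.
\end{equation}
Also $xH\approx xHx^{-1}$, so that $x\Map(W)\approx\Map(xW)$.

Finally, we recall the cube complex of \cite{ABKL}. A \emph{pocket} is a compact connected subsurface $S\subset\Sigma$ of positive genus with one boundary component. Let $\Sigma'$ be either $\Sigma$ or the closure of $\Sigma-S$ for a pocket $S$, and let $G'<G$ be the subgroup supported in $\Sigma'$. A \emph{vertex} is an isotopy class of embeddings
\[v\colon U_{1,0}\sqcup\dots\sqcup U_{r,0}\to\operatorname{int}\Sigma'\]
agreeing with a power of $\tau_i$ near the $i$th end, for each $i$. Its \emph{window} $W(v)$ is the closure of the complement of its image, and its \emph{height} $\hgt(v)$ is the genus of $W(v)$. Precomposing with $\tau_i$ gives a vertex $p_iv$ of height $\hgt(v)+1$. For each $I\subset[r]$ there is a cube $(v,I)$ of dimension $|I|$, with codimension-one faces $(v,I-\{i\})$ and $(p_iv,I-\{i\})$ for $i\in I$.

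Call this complex $X'$, or $X$ when $\Sigma'=\Sigma$. Let $X'_n$ be the union of the cubes with $\hgt(v)+|I|\le n$. The group $G'$ is transitive on vertices of each height, so it acts cocompactly on $X'_n$. The stabilizer of $(v,I)$ is $\Map(W(v))$, which is of type $F_\infty$.

\begin{proposition}[{\cite[Sections 4 and 5]{ABKL}}]\label{prop:ABKL}
The $r$--dimensional complex $X$ is contractible. In $X'$, the descending link of every vertex of sufficiently large height is $(r-2)$--connected.
\end{proposition}

The second assertion is applied in \cite{ABKL} to $X$, but the results there cover $X'$. The descending link of $v$ is a complete join over the \emph{piece complex} $\mathcal P(W(v),Q)$, where $Q$ is the set of the $r$ boundary circles of $W(v)$ facing the ends. Simplices of $\mathcal P(Z,Q)$ are disjoint collections of two-holed tori in $Z$, each having one boundary circle in $Q$. By \cite[Section 5]{ABKL}, this complex is $k$--connected when $|Q|\ge k+2$ and $Z$ has large genus, and $Q$ is allowed to omit boundary circles of $Z$. Links in a piece complex are piece complexes. So $\mathcal P(W(v),Q)$ is weakly Cohen--Macaulay of dimension $r-1$, and the same holds for any complete join over it \cite[Proposition 3.5]{HW}.

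\section{Pockets}\label{sec:pockets}

In this section we control the image of $\Map(S)$ under a quasi-isometry, for a pocket $S$. All chains are finite and have coefficients in $\FF_2$.

Let $E$ be the standard resolution of $\FF_2$ over $\FF_2G$, so that $E_k$ has basis $G^{k+1}$. Let $E^R$ be the subcomplex spanned by tuples of diameter at most $R$. Each $E^R_k$ is a finitely generated free module, and every map $G\to G$ induces a chain map of $E$. Fix an equivariant, augmentation preserving chain map $\varphi\colon E\to C_*(X)$. For an $(r-1)$--cycle $z$ of $E$, there is a unique $r$--chain $\Fill(z)$ of $X$ with boundary $\varphi(z)$, because $X$ is contractible and $r$--dimensional. The map $\Fill$ is linear and equivariant.

The first lemma is the comparison underlying Brown's criterion and its quasi-isometry invariance \cite{Brown,Alonso}.

\begin{lemma}\label{lem:compare}
\begin{enumerate}
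\item For each $R$ there is $n$ such that $\varphi(E^R_k)\subset C_k(X_n)$ for $k\le r$. In particular, if an $(r-1)$--cycle $z$ bounds in $E^R$, then $\Fill(z)\subset X_n$.
\item For each $R$ and $n$ there is $R'$ such that every $(r-1)$--cycle $z$ of $E^R$ with $\Fill(z)\subset X_n$ bounds in $E^{R'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from finite generation and equivariance.

For (2), let $A$ be the part of $E^R$ in degrees at most $r-1$, and enlarge $n$ so that $\varphi(A)\subset C_*(X_n)$. The modules $C_k(X_n)$ are of type $FP_\infty$. Resolving them and taking iterated mapping cones gives a complex $P$ of finitely generated free modules, in nonnegative degrees, with a quasi-isomorphism $\pi\colon P\to C_*(X_n)$. Since $A$ is free, there is $\psi\colon A\to P$ with $\pi\psi$ homotopic to $\varphi$. Since $E$ is a resolution, there is an augmentation preserving map $\eta\colon P\to E$, and a homotopy $\Delta$ between $\eta\psi$ and the inclusion of $A$. All these maps are equivariant, so $\eta(P_r)$ and $\Delta(A_{r-1})$ lie in some $E^{R'}$. If $\varphi(z)$ bounds in $X_n$, then $\psi z=\partial y$ for some $y\in P_r$, and $z=\partial(\eta y+\Delta z)$.
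\end{proof}

Next we find cycles that commute with $\Map(S)$ and are hard to fill.

\begin{lemma}\label{lem:cycles}
For each pocket $S$ there is $R$ such that, for every $N$, some $(r-1)$--cycle $z$ of $E^R$ has all its vertices in the centralizer of $\Map(S)$ and satisfies $\Fill(z)\not\subset X_N$.
\end{lemma}

\begin{proof}
Let $G'$ and $X'$ be associated with the complement of $S$. Then $G'$ centralizes $\Map(S)$. Inclusion of surfaces gives a $G'$--equivariant map $j\colon X'\to X$, which raises heights by the genus of $S$. By Proposition~\ref{prop:ABKL} there is $n_0$ such that $H_{r-1}(X'_{n_0})\to H_{r-1}(X'_n)$ is onto for all $n\ge n_0$.

As in the previous proof, take a complex $P$ of finitely generated free $\FF_2G'$--modules with a quasi-isomorphism $\pi\colon P\to C_*(X'_{n_0})$. Take an augmentation preserving map $\eta$ from $P$ to the standard resolution of $G'$, viewed inside $E$. The maps $\varphi\eta$ and $j\pi$ from $P$ to $C_*(X)$ are homotopic, by a $G'$--equivariant homotopy $\Delta$. Choose $R$ and $n_1$ with $\eta(P_{r-1})\subset E^R$ and $\Delta(P_{r-1})\subset C_r(X_{n_1})$.

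Let $v$ be a vertex of $X'$ with $M=\hgt(v)+r>\max\{n_0,n_1,N\}$. Let $t_i$ be the twist about a nonseparating curve in $v(Y_{i,1})$, and put
\[c_0=(1+t_1)\cdots(1+t_r)\cdot(v,[r]).\]
The $t_i$ commute and $t_i$ fixes $p_iv$. So the faces of top height cancel, and $\partial c_0\subset X'_{M-1}$. Hence there are an $r$--chain $c_1\subset X'_{M-1}$ and a cycle $y\in P_{r-1}$ with $\partial(c_0+c_1)=\pi y$. For $z=\eta y$ we get
\[\Fill(z)=jc_0+jc_1+\Delta y.\]
The $2^r$ cubes of $jc_0$ are distinct, since no nontrivial element of $\langle t_1,\dots,t_r\rangle$ is supported in the window of $jv$. They are higher than every other cube in this sum, and they do not lie in $X_N$.
\end{proof}

The \emph{windows} of an $r$--chain are the surfaces $W(v)$, for $(v,[r])$ a cube of the chain. A single window separates all the ends from each other. The common part of the windows of a tall chain with low boundary does not.

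\begin{lemma}\label{lem:pocket}
Let $b$ be an $r$--chain of $X$ with $\partial b\subset X_n$, containing a cube $(v,[r])$ with $\hgt(v)>2n$. Then there is a pocket $S'$ such that every curve lying in all the windows of $b$ lies in $S'$.
\end{lemma}

\begin{proof}
Let $V$ be the finite set of vertices $w$ for which $(w,[r])$ is a cube of $b$. Let $\hgt_i(w)$ be the position of $w(\alpha_{i,0})$, and put $\hgt_I=\sum_{i\in I}\hgt_i$, so that $\hgt=\hgt_{[r]}$. Let $O_i(w)$ be the open neighborhood of the $i$th end bounded by the geodesic representative of $w(\alpha_{i,0})$. Each set $O_i=\bigcup_{w\in V}O_i(w)$ is connected. We claim that $O=\bigcup_iO_i$ is connected too.

If not, there is a nontrivial partition $[r]=I\sqcup J$ with $O_i\cap O_j=\emptyset$ for $i\in I$ and $j\in J$. For $w,w'\in V$, the regions $O_i(w)$ with $i\in I$ and $O_j(w')$ with $j\in J$ are then pairwise disjoint. The genus of their complement is $\hgt_I(w)+\hgt_J(w')$. Thus the minima $m_I$ and $m_J$ of $\hgt_I$ and $\hgt_J$ on $V$ satisfy $m_I+m_J\ge0$.

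Among the $w\in V$ with $\hgt_I(w)=\hgt_I(v)$, choose one minimizing $\hgt_J$, and let $j\in J$. The $r$--cubes containing the face $(w,[r]-\{j\})$ are $(w,[r])$ and the cubes $(u,[r])$ with $p_ju=w$. By minimality, none of the latter belongs to $b$. So this face occurs in $\partial b$, and
\[\hgt_I(v)+m_J\le\hgt(w)\le n.\]
Symmetrically, $\hgt_J(v)+m_I\le n$. Adding gives $\hgt(v)\le2n$, a contradiction. This proves the claim.

Choose $m\ge1$ with $U_{i,m}\subset O$ for all $i$. Since $O$ is open and connected, we can join the $U_{i,m}$ into a connected subsurface of $O$ by attaching $r-1$ disjoint bands, one at a time. The result has connected boundary, so the closure of its complement is a pocket $S'$. If a curve lies in every window of $b$, its geodesic representative misses $O$, and so is contained in $S'$.
\end{proof}

\begin{proposition}\label{prop:key}
For each pocket $S$ and each $K$ there is a finite set $\cL(S,K)$ of pairs $(\cW,S')$ with the following properties.
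\begin{enumerate}
\item $\cW$ is a nonempty finite set of windows, $S'$ is a pocket, and every curve lying in all members of $\cW$ lies in $S'$.
\item For every $K$--quasi-isometry $F$ and every $x\in G$, there is $(\cW,S')\in\cL(S,K)$ such that
\[F(x\Map(S))\preceq\Map(F(x)W)\quad\text{for all }W\in\cW.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Composing $F$ with left translations, we need only consider $x=1$ and $F(1)=1$. Take $R$ from Lemma~\ref{lem:cycles}, large enough that $\Map(S)$ is generated by elements of length at most $R$. Let $n$ be given by Lemma~\ref{lem:compare}(1) for the scale $2KR+K$.

We first choose a cycle. Suppose that $z$ is an $(r-1)$--cycle of $E^R$ with $\Fill(Fz)\subset X_{2n+r}$. By Lemma~\ref{lem:compare}(2), $Fz$ bounds in some $E^{R'}$. Then $\bar FFz$ bounds in $E^{KR'+K}$, while $z+\bar FFz$ bounds a prism in $E^{R+2K}$. By Lemma~\ref{lem:compare}(1), $\Fill(z)\subset X_N$ for some $N$ depending only on $R$ and $K$. Now fix the cycle $z$ that Lemma~\ref{lem:cycles} provides for this $N$. It depends only on $S$ and $K$, and
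\begin{equation}\label{eq:tall}
\Fill(Fz)\not\subset X_{2n+r}\quad\text{for every $K$--quasi-isometry }F.
\end{equation}

Write $\Fill^+$ for the part of $\Fill$ made of the cubes not in $X_n$, and let $b=\Fill^+(Fz)$. Since $\varphi(Fz)\subset X_n$, we have $\partial b\subset X_n$. By \eqref{eq:tall}, Lemma~\ref{lem:pocket} applies to $b$.

Let $m\in\Map(S)$, and let $s\in\Map(S)$ have length at most $R$. Every vertex $u$ of $z$ commutes with $s$, so $d(mu,msu)\le R$. Therefore $mz+msz$ bounds a prism in $E^{2R}$, and $F(mz)+F(msz)$ bounds in $E^{2KR+K}$. By the choice of $n$, we have $\Fill^+(F(mz))=\Fill^+(F(msz))$. Hence
\[\Fill^+(F(mz))=b\quad\text{for all }m\in\Map(S).\]

The cycles $F(m)^{-1}F(mz)$ have their vertices in a ball about $1$ whose radius depends only on $z$ and $K$. This ball carries finitely many $(r-1)$--cycles. Let $\cB$ be the finite set of their images under $\Fill^+$. By equivariance, $F(m)^{-1}b\in\cB$ for all $m\in\Map(S)$, and in particular $b\in\cB$. For each cube $\sigma$ of $b$ the set $F(\Map(S))^{-1}\sigma$ is thus finite. This says that $F(\Map(S))\preceq\Map(W)$ for every window $W$ of $b$.

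It remains to define $\cL(S,K)$. For each chain in $\cB$ that satisfies the hypotheses of Lemma~\ref{lem:pocket}, include its set of windows, paired with a pocket given by that lemma.
\end{proof}

\section{Re-marking}\label{sec:remark}

We now describe a source of quasi-isometries. It adapts Dyubina's observation \cite{Dyubina} that a bi-Lipschitz bijection of lamp groups induces a quasi-isometry of wreath products.

Fix a $(g,h)$--structure engulfed by our $(0,1)$--structure, with preferred embeddings $\iota_j$, and let $H=PB(g,h,r)<G$. For a family of elements $a_j\in\Map(Y^h)$, one for each piece, write
\[[a_j]=\prod_j\iota_ja_j\iota_j^{-1}\in\PMap(\Sigma).\]
If the $a_j$ lie in a fixed finite set, then these products are uniformly bounded. The classes $x[a_j]$ with $x\in H$ form a group $\widehat H$.

Let $\cM$ be the set of isotopy classes of the embeddings $x\iota_j$, for $x\in H$ or equivalently $x\in\widehat H$. The group $\Map(Y^h)$ acts on $\cM$ by precomposition, and its quotient $\overline M$ by the boundary twists acts freely. Each orbit contains at most one $\iota_j$. A \emph{re-marking} is a function $a\colon\cM\to\Map(Y^h)$ with finite image such that $\theta(\mu)=\mu\,a(\mu)$ is injective. It defines a map
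\[\Theta\colon\widehat H\to\widehat H,\qquad\Theta(x)=x\,[a(x\iota_j)].\]

\begin{lemma}\label{lem:remark}
The map $\Theta$ is injective, and its image is the set of $y\in\widehat H$ with $y\iota_j\in\theta(\cM)$ for all $j$. If $\Theta$ maps a coset $fH$ onto a subgroup $H'<H$, then $H'$ is finitely generated and $x\mapsto\Theta(fx)$ is a quasi-isometry $H\to H'$.
\end{lemma}

\begin{proof}
We have $\Theta(x)\iota_j=\theta(x\iota_j)$. Define $\bar a$ on $\theta(\cM)$ by $\bar a(\theta\mu)=a(\mu)^{-1}$. Then $y\mapsto y[\bar a(y\iota_j)]$ is inverse to $\Theta$ on the stated set.

Fix $s\in H$. Outside a finite set of indices we have $s\iota_j=\iota_{s(j)}$, and so $a(xs\iota_j)=a(x\iota_{s(j)})$ for all $x$. The corresponding factors cancel in
\[\Theta(x)^{-1}\Theta(xs)=[a(x\iota_j)]^{-1}\,s\,[a(xs\iota_j)].\]
As $x$ varies, this element therefore ranges over a finite set. The same holds for $\Theta^{-1}$, wherever it is defined. Letting $s$ run through generators of $H$ shows that $H'$ is finitely generated and that our bijection is Lipschitz. Letting $s$ run through generators of $H'$ shows that its inverse is Lipschitz.
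\end{proof}

\begin{lemma}\label{lem:block}
Let $f=[f_j]$, where the $f_j$ lie in a finite set. Then there is a quasi-isometry $F$ of $H$ such that the classes $F(x)^{-1}fx$ are uniformly bounded.
\end{lemma}

\begin{proof}
Put $a(\iota_jf_j)=f_j^{-1}$. Put $a(\iota_j)=f_j$ if $\iota_j\ne\iota_jf_j$ in $\cM$, and $a=1$ elsewhere. Then $\theta$ is the involution exchanging each $\iota_j$ with $\iota_jf_j$. For $x\in H$ and almost all $j$ we have $fx\iota_j=\iota_{x(j)}f_{x(j)}$. So the re-marking cancels $f$ on almost every piece, and $\Theta(fx)\in H$. In the same way $\Theta^{-1}(H)\subset fH$. By Lemma~\ref{lem:remark}, $F(x)=\Theta(fx)$ is a quasi-isometry, and $F(x)^{-1}fx=[a(fx\iota_j)]^{-1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We take the three parts in order, working with $G$ throughout.

\subsection{Quasi-isometries}

The first step is to recognize Dehn twists.

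\begin{proposition}\label{prop:twist}
For each nonseparating curve $\gamma$ and each $K$, there is a finite set $\cD(\gamma,K)$ of nonseparating curves such that every $K$--quasi-isometry $F$ satisfies $F(\tw\gamma)\approx\tw\delta$ for some $\delta\in F(1)\cD(\gamma,K)$.
\end{proposition}

\begin{proof}
We begin with some choices that depend only on $\gamma$ and $K$. Let $S$ be a pocket containing $\gamma$. Consider the finitely many windows $W$ occurring in the lists $\cL(S',K)$, for $(\cW,S')\in\cL(S,K)$. Choose $n$ so that $W_n$ contains $S$, as well as $uW$ for all these $W$ and all $u\in G$ of length at most $K$. Applying Proposition~\ref{prop:key} to $\bar F$ at the point $F(x)$ gives
\begin{equation}\label{eq:back}
\bar F\big(\Map(F(x)S')\big)\preceq\Map(xW_n)\quad\text{for all }x\in G,\ (\cW,S')\in\cL(S,K).
\end{equation}

Let $\beta$ be a nonseparating curve in $Y_{1,n+1}$. Let $\beta_1,\dots,\beta_k$ be nonseparating curves of the surface $W_{n+1}-\gamma$ that fill it. By change of coordinates there is $x_j\in\Map(W_{n+1})$ fixing $\gamma$ with $x_j\beta=\beta_j$. Put $x_0=1$. Every element of $\bigcap_{j=0}^k\Map(x_jW_n)$ is supported in $W_n$ and fixes each $\beta_j$. In the stabilizer of these curves in $\Map(W_{n+1})$, the twists about $\gamma$ and $\partial W_{n+1}$ generate a finite index subgroup. Among these multitwists, only the powers of $T_\gamma$ are supported in $W_n$. Therefore
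\begin{equation}\label{eq:pin}
\bigcap_{j=0}^k\Map(x_jW_n)\approx\tw\gamma.
\end{equation}

Now let $F$ be a $K$--quasi-isometry, and let $(\cW_j,S_j')\in\cL(S,K)$ be the pair given by Proposition~\ref{prop:key} at $x_j$. Put $\mathcal V=\bigcup_jF(x_j)\cW_j$. Since $x_j$ commutes with $T_\gamma$, we have $\tw\gamma\approx x_j\tw\gamma\subset x_j\Map(S)$. By \eqref{eq:int},
\[F(\tw\gamma)\preceq\bigcap_{W\in\mathcal V}\Map(W).\]
So this intersection contains an element $y\ne1$. For large $m$, the class $y$ is reducible and of infinite order on the interior of $W_m$. It thus has an essential reduction curve, which is disjoint from every curve fixed by $y$ \cite{BLM}. Since $y$ fixes all curves outside any one $W\in\mathcal V$, this curve lies in every member of $\mathcal V$.

Let $\delta$ be any curve lying in every member of $\mathcal V$. Then $\delta$ lies in each pocket $F(x_j)S_j'$. By \eqref{eq:back}, $\bar F(\tw\delta)\preceq\Map(x_jW_n)$ for all $j$. By \eqref{eq:int} and \eqref{eq:pin}, $\bar F(\tw\delta)\preceq\tw\gamma$. A coarse embedding $\ZZ\to\ZZ$ is coarsely surjective, so $\bar F(\tw\delta)\approx\tw\gamma$, that is, $F(\tw\gamma)\approx\tw\delta$.

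Twists about distinct curves have no common nontrivial power. Hence $\delta$ is the \emph{only} curve lying in every member of $\mathcal V$. If $\delta$ were separating then, lying in a pocket, it would bound a pocket. The complementary components of a window are noncompact, so this pocket would lie in every member of $\mathcal V$, contradicting uniqueness. Thus $\delta$ is nonseparating.

Finally, the elements $F(1)^{-1}F(x_j)$ lie in a ball independent of $F$. So there are finitely many possibilities for $F(1)^{-1}\mathcal V$, and hence for $F(1)^{-1}\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $F$ be a $K$--quasi-isometry. For a nonseparating curve $\gamma$, define $F_*\gamma$ by $F(\tw\gamma)\approx\tw{F_*\gamma}$. Then $F_*$ is a permutation of the nonseparating curves, with inverse $\bar F_*$. Applying Proposition~\ref{prop:twist} to $y\mapsto F(xy)$ gives
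\begin{equation}\label{eq:unif}
F(x)^{-1}F_*(x\gamma)\in\cD(\gamma,K)\quad\text{for all }x\in G.
\end{equation}
In particular $F(\Stab\gamma)\preceq\Stab(F_*\gamma)$. If a nonseparating curve $\beta$ is disjoint from $\gamma$, it follows that a nontrivial power of $T_{F_*\beta}$ fixes $F_*\gamma$, so $F_*\beta$ and $F_*\gamma$ are disjoint. The same applies to $\bar F_*$. By Theorem~\ref{thm:HV}, $F_*$ is induced by some $f\in\Map^\pm(\Sigma)$.

Put $e(x)=F(x)^{-1}fx$. By \eqref{eq:unif}, $e(x)\gamma\in\cD(\gamma,K)$ for every nonseparating $\gamma$. Each $W_n$ with $n\ge1$ is filled by finitely many nonseparating curves, so the Alexander method gives:
\begin{itemize}
\item[($*$)] for every curve $\beta$, the curves $e(x)^{\pm1}\beta$ lie in a finite set depending only on $\beta$ and $K$.
\end{itemize}
Here the assertion about inverses is obtained by applying the argument to $\bar F$ at the point $F(x)$.

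We next bound the length of $e(x)\beta'$ uniformly over all standard curves $\beta'$. With finitely many exceptions, these have the form $\tau_i^N\beta$, where $\beta$ belongs to a finite set of curves in $U_{i,1}$. Fix $i$ and $\beta$, and choose $t\in G$ agreeing with $\tau_i$ on $U_{i,0}$. Choose $m$ so that every element of $G$ of length at most $Kd(1,t)+K$ is isometric outside $W_m$. By ($*$) there is $D$ such that $e(y)^{-1}W_m$ lies in $W_D$ for all $y\in G$. The curves with $N\le D$ are covered by ($*$), so let $N>D$. For $0\le k\le N-D$, consider
\[\beta_k=F(xt^k)^{-1}fx\,t^N\beta=e(xt^k)\,t^{N-k}\beta.\]
The curve $t^{N-k}\beta$ lies outside $W_D$, so $\beta_k$ lies outside $W_m$. Hence $\beta_{k+1}=F(xt^{k+1})^{-1}F(xt^k)\beta_k$ has the same length as $\beta_k$. Thus $\beta_0=e(x)\tau_i^N\beta$ has the same length as $\beta_{N-D}=e(xt^{N-D})t^D\beta$, which is bounded by ($*$).

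By Lemma~\ref{lem:bounded}(3), the classes $e(x)$ have uniformly bi-Lipschitz representatives. These send a fixed essential simple loop through the base point to a loop of bounded length, which by ($*$) is homotopic to one of finitely many geodesics. So they move the base point a bounded distance. Thus $e(x)$ is $L$--bounded, with $L$ depending only on $K$.

For uniqueness, suppose that $f'$ has the same property, and let $f''=f^{-1}f'$. The classes $x^{-1}f''x$ are uniformly bounded. For a nonseparating curve $\gamma$, the curves $x^{-1}f''\gamma$ with $x\in\Stab(\gamma)$ then form a finite set. The only curve with finite $\Stab(\gamma)$--orbit is $\gamma$. So $f''$ fixes every nonseparating curve, and $f''=1$.
\end{proof}

\subsection{Quasiconformal maps}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The permutation $F_*$ depends only on the class of $F$ in $\QI(G)$, and $(FF')_*=F_*F'_*$. So $F\mapsto f$ is a homomorphism. Its image lies in $\QC(\Sigma)$, since $f=F(1)e(1)$.

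If $f\in\QC(\Sigma)$ normalizes $G$, then it is the image of $x\mapsto fxf^{-1}$. This applies to all of $B(0,1,r)$. It also applies to an orientation reversing diffeomorphism that preserves every piece and commutes with the $\tau_i$. It is therefore enough to realize a pure, orientation preserving $f\in\QC(\Sigma)$ with $\Phi(f)=0$.

The curve $f\alpha_{i,k}$ has position $k$ and uniformly bounded length. By Lemma~\ref{lem:bounded}(2) there is $D$ such that, for $k\ge D$, it lies in the block between $\alpha_{i,k-D}$ and $\alpha_{i,k+D}$. It cuts this block into two surfaces of genus $D$, and up to translation there are finitely many possibilities for it. For each odd multiple $k$ of $D$, choose a class supported in the block that takes $\alpha_{i,k}$ to $f\alpha_{i,k}$, using finitely many models. Let $f'$ be the product of these classes. By Lemma~\ref{lem:block} for the engulfed $(0,2D)$--structure, and the uniqueness in part (1), $f'$ is in the image.

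The class $f'^{-1}f$ fixes $\alpha_{i,k}$ for every odd multiple $k$ of $D$. It is thus the product of an element of $\Map(W_D)$ and a class $[f_j]$ for the engulfed $(rD,2D)$--structure with core $W_D$. Since $[f_j]$ is bi-Lipschitz, the $f_j$ take finitely many values modulo boundary twists, and the twisting along the curves between blocks is bounded. So the $f_j$ may be taken from a finite set, and Lemma~\ref{lem:block} applies again.
\end{proof}

\subsection{Quasi-isometric groups}

Let $\Gamma$ be a finitely generated group. Let $q\colon\Gamma\to G$ be a quasi-isometry with quasi-inverse $\bar q$, both preserving the identity. The maps $F_a(x)=q(a\bar q(x))$, for $a\in\Gamma$, are quasi-isometries with uniform constants, and they define a homomorphism $\Gamma\to\QI(G)$. Parts (1) and (2) give a homomorphism $\rho\colon\Gamma\to\QC(\Sigma)$ and a constant $L$ such that
\begin{equation}\label{eq:close}
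q(a)^{-1}\rho(a)\ \text{ is $L$--bounded for all }a\in\Gamma.
\end{equation}
Replace $\Gamma$ by the finite index subgroup $\rho^{-1}(\PMap(\Sigma))$, which contains $\ker\rho$. By Lemma~\ref{lem:bounded}(1), the difference $\Phi\rho-\Phi q$ is bounded. In particular $\Phi\rho(\Gamma)$ has finite index in $\Phi(G)$. Put $\Gamma^{(i)}=\ker(\Phi_i\rho)$.

\begin{lemma}\label{lem:support}
If $\Lambda<\Gamma^{(i)}$ is finitely generated, then all elements of $q(\Lambda)$ are rigid on a common $U_{i,m}$. Moreover, $\ker\rho$ is locally finite.
\end{lemma}

\begin{proof}
Following a path in $\Lambda$, write an element of $q(\Lambda)$ as $u_1\cdots u_k$, where the $u_j$ lie in a fixed finite set and every initial subproduct lies in $q(\Lambda)$. Since $\Phi_i$ is bounded on $q(\Lambda)$, we have $|\Phi_i(u_j\cdots u_k)|\le C$ for a uniform $C$. If all the $u_j$ are rigid on $U_{i,m_0}$, then their product is rigid on $U_{i,m_0+C}$.

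If $\Lambda<\ker\rho$, this applies to all ends at once, and the elements of $q(\Lambda)$ are uniformly bounded by \eqref{eq:close}. By Lemma~\ref{lem:bounded}(1), $q(\Lambda)$ is finite, and hence so is $\Lambda$.
\end{proof}

Let $N_i$ be the normal subgroup of those $a\in\Gamma$ such that $\rho(a)$ fixes every curve in some neighborhood of the $i$th end. It is contained in $\Gamma^{(i)}$.

\begin{lemma}\label{lem:germ}
The index of $N_i$ in $\Gamma^{(i)}$ is finite.
\end{lemma}

\begin{proof}
Since $q(a)$ is isometric near the ends, \eqref{eq:close} shows that $\rho(a)$ has a representative that distorts lengths by a factor of at most $L$ on some $U_{i,m(a)}$. For $a$ in a finitely generated subgroup of $\Gamma^{(i)}$, Lemma~\ref{lem:support} allows us to take $m(a)$ constant.

Let $a\in\Gamma^{(i)}$. For large $k$, Lemma~\ref{lem:bounded}(2) shows that this representative moves $Y_{i,k}$ a distance bounded in terms of $L$. So the restriction of $\rho(a)$ to $Y_{i,k}$ is one of at most $C$ isotopy classes of embeddings, where $C$ depends only on $L$. Among any $C+1$ elements of $\Gamma^{(i)}$ there are thus two, $a$ and $a'$, whose restrictions agree for infinitely many $k$. We claim that $c=a^{-1}a'\in N_i$, which proves the lemma.

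Take two such large indices $k$ and $k'\ge k+2$, and let $Z$ be the subsurface between $Y_{i,k}$ and $Y_{i,k'}$. Then $\rho(c)$ has a representative that is the identity on these two pieces, and so restricts to an element of $\Map(Z)$. By the first paragraph applied to $\langle c\rangle$, all powers of this element stretch the curves of $Y_{i,k}\cup Z\cup Y_{i,k'}$ by at most $L$. It therefore has finite order, and is trivial because $\Map(Z)$ is torsion-free. Letting $k'\to\infty$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3) and Corollary~\ref{cor:tf}]
Let $D$ be given by Lemma~\ref{lem:bounded}(2) for $L$ times the largest length of a curve $\alpha_{i,1}$. Choose $a_i\in\Gamma$ with $h_i=\Phi_i\rho(a_i)>D$. By Lemma~\ref{lem:germ}, the subgroup
\[\Gamma_0=\bigcap_i\langle a_i\rangle N_i\]
has finite index in $\Gamma$.

We first conjugate $\rho(\Gamma_0)$ into $G$. Write $\sigma_i=\rho(a_i)$. There is $k$ such that $\sigma_i\alpha_{i,l}$ lies in $U_{i,l+1}$ for all $l\ge k$ and all $i$. The curves $\sigma_i^n\alpha_{i,k}$, for $n\ge0$, are then disjoint and exit the $i$th end. They cut $U_{i,k}$ into surfaces of genus $h_i$, and a representative of $\sigma_i$ carries each of these to the next. So there is a homeomorphism $u$ of $U_{i,k}$, fixing the boundary, with $u\tau_i^{h_i}=\sigma_iu$: define it on the first $h_i$ pieces and extend by this equation. Do this in every end, and extend $u$ by the identity on $W_k$.

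For $a\in\Gamma_0$, the class $u^{-1}\rho(a)u$ acts as a power of $\tau_i$ on all curves near the $i$th end, for each $i$. It thus differs from an element of $G$ by a class fixing all curves outside a compact set. Such a class is compactly supported, by the Alexander method. Hence $u^{-1}\rho(\Gamma_0)u<G$.

The kernel of the resulting homomorphism $\Gamma_0\to G$ is locally finite by Lemma~\ref{lem:support}, and its image has flux of finite index. If the original group is torsion-free then $\ker\rho$ is trivial, which proves Corollary~\ref{cor:tf}. Since $u$ permutes the compact subsurfaces, it remains to show that $\rho(\Gamma_0)$ contains a finite index subgroup of each $\Map(W_n)$.

Let $\Gamma_c=\Gamma_0\cap\ker(\Phi\rho)$, so that $\rho(\Gamma_c)<\Map_c(\Sigma)$. For $x\in\Map(W_n)$, the element $\Phi\rho(\bar q(x))$ is uniformly bounded, so $\bar q(x)$ is uniformly close to $\Gamma_c$. Choose $a_x\in\Gamma_c$ with $q(a_x)$ uniformly close to $x$, taking the identity for $x=1$. As $s$ ranges over finitely many generators of $\Map(W_n)$, the elements $a_x^{-1}a_{xs}$ lie in a finite subset of $\Gamma_c$. So all the $a_x$ lie in a finitely generated subgroup of $\Gamma_c$, whose image under $\rho$ is contained in some $\Map(W_m)$ with $m\ge n$. The classes $x^{-1}\rho(a_x)$ then lie in $\Map(W_m)$, and they are uniformly bounded by \eqref{eq:close}. By Lemma~\ref{lem:bounded}(1) they form a finite set. Thus finitely many right cosets of $\rho(\Gamma_0)$ cover $\Map(W_n)$, as required.
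\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

We use the notation of Section~\ref{sec:remark}, and Whyte's theorem \cite{Whyte} that every quasi-isometry between finitely generated nonamenable groups is at bounded distance from a bijection. After composing with a transposition, the bijection preserves the identity. The group $\overline M$ is finitely generated and nonamenable. In each $\overline M$--orbit of $\cM$ we will choose a base point, always taking $\iota_j$ when the orbit contains it.

\subsection{Infinite kernel}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(1)]
Take $H=G$. Let $A_p$ be the quotient of $H_1(\Sigma;\ZZ/p)$ by the classes of separating curves. It is the direct sum of one copy of $A=(\ZZ/p)^2$ for each piece, and these summands are orthogonal for the intersection form. The group $\Gamma_p=A_p\rtimes G$ is generated by $G$ and the class of one nonseparating curve. Write its elements as $x\lambda$ with $x\in G$ and $\lambda=(\lambda_j)\in A_p$, and call $(x\iota_j,\lambda_j)$ the $j$th \emph{labeled piece} of $x\lambda$.

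Apply Whyte's theorem to the projection $\overline M\times A\to\overline M$, and copy the resulting bijection to each orbit. This gives a function $a\colon\cM\times A\to\Map(Y^1)$ with finite image, such that $a(\iota_j,0)=1$ and $(\mu,\kappa)\mapsto\mu\,a(\mu,\kappa)$ is a bijection $\cM\times A\to\cM$. Define
\[\Theta\colon\Gamma_p\to G,\qquad\Theta(x\lambda)=x\,[a(x\iota_j,\lambda_j)].\]
Almost all factors are trivial, and the embedding $\Theta(x\lambda)\iota_j$ determines the $j$th labeled piece. As in Lemma~\ref{lem:remark}, it follows that $\Theta$ is a bijection.

Right multiplication by a generator of $\Gamma_p$ only reindexes the labeled pieces, outside a fixed finite set of indices. So the cancellation in Lemma~\ref{lem:remark} shows that $\Theta$ is Lipschitz. Conversely, suppose that $\Theta(x'\lambda')=\Theta(x\lambda)s$ for a generator $s$ of $G$. Outside a fixed finite set of indices, the $j$th labeled piece of $x'\lambda'$ is then the $s(j)$th labeled piece of $x\lambda$. By the same cancellation, $s'=x^{-1}x'$ lies in a fixed finite set and agrees with $s$ on those pieces. So $\lambda'-s'^{-1}\lambda$ is supported on a fixed finite set of pieces. Hence $(x\lambda)^{-1}x'\lambda'$ lies in a fixed finite set, and $\Theta^{-1}$ is Lipschitz.
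\end{proof}

\subsection{Infinite index}

A \emph{$3$--spin structure} on a surface is a class in the first cohomology of its unit tangent bundle, with coefficients in $\ZZ/3$, that takes the value $1$ on the fiber. Two such structures differ by a cohomology class of the surface. A structure $\xi$ assigns a winding number $\xi(c)$ to each oriented simple closed curve. With suitable sign conventions,
\[\xi(T_\beta c)=\xi(c)+\langle c,\beta\rangle\,\xi(\beta),\]
and the winding numbers of the boundary of a compact subsurface add up to its Euler characteristic \cite{HJ}. Consequently, if $\beta$ and $\beta'$ cobound a subsurface of genus one, then $T_\beta T_{\beta'}^{-1}$ changes every structure by $\pm2\langle\,\cdot\,,\beta\rangle$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(2)]
Take $H=PB(0,3,r)$. Since $\chi(Y^3)\equiv0\bmod3$, there is a $3$--spin structure $\xi$ on $\Sigma$ such that $\iota_j^*\xi$ depends only on the end containing the $j$th piece. The homology of $\Sigma$ is generated by that of the pieces, so a structure is determined by its restrictions to them. Let $H_\xi$ be the stabilizer of $\xi$ in $H$. It is torsion-free, since $G$ is. Maps $T_\beta T_{\beta'}^{-1}$ in different pieces take $\xi$ to different structures. So $H_\xi$ has infinite index and does not contain $\Map_c(\Sigma)$.

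Call $\mu=x\iota_j\in\cM$ \emph{good} if $\mu^*\xi=\iota_j^*\xi$. This is well defined, because $\mu$ determines the end containing the $j$th piece. For any $\mu$, the two structures have the same boundary values. Indeed, each boundary curve of $\mu(Y^3)$ cobounds, with the boundary curve of a distant piece, a subsurface whose genus is divisible by $3$. The difference $\mu^*\xi-\iota_j^*\xi$ is therefore a sum of classes $\langle\,\cdot\,,\beta\rangle$, for nonseparating curves $\beta\subset Y^3$. It can be removed by maps $T_\beta T_{\beta'}^{-1}$, so every orbit has a good base point $\mu_0$. The good elements of that orbit form the set $\mu_0\overline M_0$, where $\overline M_0$ is the stabilizer of $\iota_j^*\xi$. This is one of at most $r$ finite index subgroups of $\overline M$.

Whyte's theorem gives bijections $\overline M\to\overline M_0$ at bounded distance from the identity map. They define a re-marking with $a(\iota_j)=1$, for which $\theta(\cM)$ is the set of good elements. By Lemma~\ref{lem:remark}, $\Theta(H)=H_\xi$, and $H_\xi$ is finitely generated and quasi-isometric to $H$.

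Suppose finally that $\psi$ is an isomorphism from a finite index subgroup $G_0<G$ onto a finite index subgroup of $H_\xi$. Then $\Theta^{-1}\psi$ extends to a quasi-isometry of $G$, and $\Theta^{-1}$ changes each element by a uniformly bounded right factor. By Theorem~\ref{thm:main}(1), there is a unique $f$ such that the classes $\psi(x)^{-1}fx$, for $x\in G_0$, are uniformly bounded. For $y\in G_0$, the class $\psi(y)^{-1}fy$ has the same property, so $\psi(y)=fyf^{-1}$. Since $G_0$ contains the normal subgroup $\Map_c(\Sigma)$, so does $H_\xi$, a contradiction.
\end{proof}

\end{document}
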